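\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\LE}{{\rm LE}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

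\begin{document}
\title{\bf\large The noise sensitivity exponent of three-dimensional loop-erased random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We view three-dimensional loop-erased random walk (LERW) as a branch of the wired uniform spanning tree on a lattice of mesh $1/n$, and resample the outgoing edge of each vertex with probability $\eps$. We prove that the critical amount of noise is $\eps=n^{-1+o(1)}$. If $\eps\ll 1/(n\log n)$, the branches before and after resampling have the same scaling limit. If $\eps\gg(\log n)/n$, they converge in the natural parametrization to two independent copies of the scaling limit of LERW. This exponent is therefore explicit, although the dimension of the curve is unknown.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Introduction and main results}

Once a critical lattice model is known to have a scaling limit, one may ask how the limit depends on the microscopic configuration. What fraction of the local variables must be resampled before the macroscopic picture is forgotten? For planar percolation, the study of this question was begun by Benjamini, Kalai and Schramm \cite{BKS} and made quantitative by Schramm and Steif \cite{SSt}. Garban, Pete and Schramm \cite{GPS} found the answer, which is $n^{-3/4+o(1)}$ on the triangular lattice of mesh $1/n$. These works use Fourier analysis of product measures, and the value of the exponent comes from Schramm--Loewner evolution.

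Neither tool is available for the three-dimensional loop-erased random walk (LERW), a model introduced by Lawler \cite{Law}. Its static theory is nevertheless well developed. Kozma \cite{Koz} constructed the scaling limit. Shiraishi \cite{Shi} proved the existence of the growth exponent $\beta\in(1,5/3]$, whose value is unknown. Li and Shiraishi \cite{LS} proved convergence in the natural parametrization. Recently Cai, Croydon, Li and Shiraishi \cite{CCLS}, building on \cite{SS,Cai}, characterized the limit through the Brownian loop soup and proved its universality for a large class of reversible networks.

In this article we determine the noise sensitivity exponent of 3D LERW, regarded as a function of the oriented uniform spanning tree.

\medskip

Let $\bD$ be the open unit ball of $\mathbb R^3$ and let $D=\bD\cap n^{-1}\mathbb Z^3$. Let $T$ be the wired uniform spanning tree of $D$, oriented towards the boundary. Each vertex of $D$ then carries one outgoing edge, which we call its {\bf arrow}, and $T$ is uniform among all arrow configurations without cycles. The path $\gamma$ which follows the arrows from the origin is LERW in $D$.

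Fix $\eps=\eps_n\in(0,1]$. Let $S\subset D$ contain each vertex with probability $\eps$, independently of the other vertices and of $T$. Write
\[
\cF_n=\sigma\big(S,\ \text{the arrows of $T$ outside }S\big).
\]
Given $(T,S)$, let $T'$ be uniform among the trees which agree with $T$ outside $S$, and let $\gamma'$ be its branch from the origin. Given $\cF_n$, the trees $T$ and $T'$ are independent and have the same law.

Let $\eta_n$ and $\eta_n'$ be the curves $\gamma$ and $\gamma'$ run at $f_n$ steps per unit time, where $f_n\asymp n^\beta$ is the scaling factor of \cite{LS}. By \cite{LS}, each of them converges weakly to a curve $\eta$. The distance between two curves with durations $t_1,t_2$ is $|t_1-t_2|+\max_{s\in[0,1]}|\lambda_1(st_1)-\lambda_2(st_2)|$. Our main result concerns the joint limit.

\begin{thm}\label{main}
As $n\to\infty$, the following hold.
\begin{itemize}
\item[{\rm(i)}] If $\eps n/\log n\to\infty$, then $(\eta_n,\eta_n')$ converges weakly to a pair of independent copies of $\eta$.
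\item[{\rm(ii)}] If $\eps n\log n\to0$, then $(\eta_n,\eta_n')$ converges weakly to $(\eta,\eta)$.
\end{itemize}
\end{thm}

Part (i) can also be read as a universality result. Consider the Markov chain which follows the arrows of $T$ deterministically outside $S$ and makes a simple random walk step at the vertices of $S$. Given $\cF_n$, the curve $\gamma$ has the law of the loop-erasure of this chain. The next theorem says that this quenched law has the usual scaling limit.

\begin{thm}\label{quenched}
If $\eps n/\log n\to\infty$, then $\bE[f(\eta_n)\mid\cF_n]\to\bE f(\eta)$ in probability for every bounded continuous $f$.
\end{thm}

If the positions of the noise are hidden, the logarithm is not needed. Let $\widetilde T$ be obtained from $T$ by replacing the arrows in $S$ with independent uniform ones, cycles being allowed.

\begin{thm}\label{hidden}
If $\eps n\to\infty$, then $\bE[f(\eta_n)\mid\widetilde T]\to\bE f(\eta)$ in probability for every bounded continuous $f$.
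\end{thm}

We add some comments on these results.

\begin{rem}
1) At $\eps=1/n$, about $n^{\beta-1}$ vertices of $\gamma$ are resampled. Heuristically, such a vertex matters only if the branch from one of its neighbors travels far before meeting $\gamma$. The expected number of vertices of $\gamma$ with this property is comparable to the capacity of $\gamma$, which is of order $n$. This is why $\beta$ does not appear in Theorem \ref{main}.

\smallskip\noindent
2) The chain of Theorem \ref{quenched} is neither reversible nor elliptic, and it may be deterministic at all but a fraction $n^{-1+o(1)}$ of the vertices. It lies outside the hypotheses of the universality theorems of \cite{Koz,CCLS}, and it is not a small perturbation of simple random walk in the sense of \cite{BK}.

\smallskip\noindent
3) Other perturbations of spanning trees have been studied. See \cite{BDW} for the deletion of edges from the planar tree, and \cite{MMX} for the recovery of a spanning tree planted in the complete graph.

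\smallskip\noindent
4) Theorem \ref{main} determines the exponent but not the order of the threshold: a factor $\log^2n$ separates its two hypotheses. We expect both logarithms to be unnecessary. We also do not prove the analogue of (i) for the dynamics which updates one arrow at a time, and we obtain no new information on $\beta$.
\end{rem}

\subsection{Some words about the proof}

Most of the work goes into Theorem \ref{main}(i). We first replace $\cF_n$ by a larger $\sigma$-field, which contains a noisy hint about each erased arrow. Given the hints, $T$ is the spanning tree of a random walk in a random environment $\omega$. The law of $\omega$ is a product measure weighted by the partition function of the tree.

Let $h$ be a bounded harmonic function of this walk with given boundary values. Because of the weight, $\bE h$ is exactly harmonic for simple random walk. The function $x\mapsto\Cov(h(z),h(x))$ solves a Poisson equation with an explicit non-negative source. We compare this source with the quadratic variation of $h$ along the walk, whose total mean is bounded. The comparison loses only a factor $(\log n)/\eps$, provided that the error rates of the hints are spread evenly over dyadic scales. The Green's function at macroscopic distances is of order $1/n$, so we obtain the key $L^2$-estimate
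\begin{equation}\label{KEY}
\Var\big(\text{average of $h$ over a ball of radius }\rho\big)\le \frac{C\log n}{\rho\,\eps n}.
\end{equation}

The estimate holds in every subdomain of $D$. In particular it holds in the complement of a branch of $T$, where it shows that the walk in $\omega$ hits branches as simple random walk does. We use this twice. First we upgrade \eqref{KEY} to locally uniform convergence of harmonic functions. Then we bound from below the mass of the loops of $\omega$ which meet both $\gamma$ and a fixed set. A one-sided bound is enough, since the averaged law of $\gamma$ is known exactly. This verifies the identity by which \cite{CCLS} characterizes the scaling limit.

Several ingredients are borrowed. The one-site decomposition in Section \ref{sec:key} is familiar from Kalikow's work \cite{Kal}, and exact averaging identities for posterior measures go back to Nishimori \cite{Nis}. Lemma \ref{merge} adapts Schramm's finiteness argument \cite{Sch}. The plan of identifying a limit through loop masses is that of \cite{CCLS}.

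Theorem \ref{main}(ii) has a separate and elementary proof. We explore all vertices which $\gamma'$ could possibly visit, and show that the exploration is subcritical when branches are weighted by their diameters.

Sections \ref{sec:not} and \ref{sec:lerw} contain notation and facts about LERW. The estimate \eqref{KEY} is proved in Section \ref{sec:key}. Harmonic functions and loop masses are treated in Sections \ref{sec:harm} and \ref{sec:loop}. Section \ref{sec:sens} proves Theorems \ref{main}(i), \ref{quenched} and \ref{hidden}, and Section \ref{sec:stab} proves Theorem \ref{main}(ii).

\section{Notation and background}\label{sec:not}
\subsection{General notation}

Except in Section \ref{sec:stab} we work on $n^{-1}\mathbb Z^3$, with $n\ge2$. The set of its six steps is $\cE$. For $U\subset D$, we write $\partial U$ for the outer vertex boundary. We write $B(z,r)$ for the open Euclidean ball, and use the same symbol for a subset of $\mathbb R^3$ and for its set of lattice points. For $p,q\in\mathbb R^{\cE}$ we set $\langle p,q\rangle=\sum_ep_eq_e$ and $\bar q=\frac16\sum_eq_e$. The uniform probability vector on $\cE$ is denoted by $\mathbf u$. Constants $c,C$ may change from line to line, and subscripts indicate their dependence on parameters. Standard estimates for simple random walk (SRW) can be found in \cite{LL}.

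\subsection{Weighted forests and loop masses}

A {\bf forest} of $U\subset D$ is a map $a:U\to\cE$ such that following the arrows from any vertex leads out of $U$. Let $\cT(U)$ be the set of forests of $U$, so that $T$ is uniform on $\cT(D)$. We write $\gamma_x$ for the branch from $x$ and $\xi_x\in\partial U$ for its last point.

An {\bf environment} is a family $\omega=(\omega_x)$ of probability vectors on $\cE$. Let $P^\omega_x$ be the law of the walk $X$ started at $x$ with these transition probabilities. A superscript $0$ always refers to SRW. Set
\[
Z_U=Z_U(\omega)=\sum_{a\in\cT(U)}\prod_{x\in U}\omega_x(a_x).
\]
By the matrix-tree theorem, $Z_U$ is the determinant of the identity minus the transition matrix restricted to $U$. It is positive if and only if the walk leaves $U$ almost surely from every starting point. In that case Wilson's algorithm \cite{Wil}, run in any order, samples a forest with probability proportional to its weight. In particular, for the walk stopped on leaving $U$ and a simple path $\lambda$ from $x$ to $\partial U$,
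\begin{equation}\label{LEweight}
P_x^\omega(\LE(X)=\lambda)=\omega(\lambda)\,Z_{U\setminus\lambda}/Z_U,
\end{equation}
where $\omega(\lambda)$ is the product of the transition probabilities along $\lambda$.

Suppose now that $Z_D>0$ and stop the walk on leaving $D$. Let $\lambda$ be a possible value of $\LE(X)$ under $P_0^\omega$, and let $F\subset D$ be disjoint from $\lambda$. For $w\in\lambda\cap D$ define
\[
\sA(y,w)=P^\omega_y(X\text{ first hits $\lambda$ at }w)\quad(y\in D\setminus\lambda),\qquad
\sB(w,y)=P^\omega_w(X\text{ first hits $F$ at }y)\quad(y\in F).
\]
We regard $\sA\sB$ as a matrix indexed by $F$. The following formula is classical.

\begin{lem}\label{avoid}
We have $P_0^\omega(X\cap F=\emptyset\mid\LE(X)=\lambda)=e^{-\Lambda^\omega(\lambda,F)}$, where
\begin{equation}\label{Lambda}
\Lambda^\omega(\lambda,F):=\log\frac{Z_{D\setminus\lambda}Z_{D\setminus F}}{Z_DZ_{D\setminus(\lambda\cup F)}}
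=\sum_{k\ge1}\frac1k\tr(\sA\sB)^k .
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from \eqref{LEweight} applied in $D$ and in $D\setminus F$. Let $L$ be the identity minus the transition matrix of the walk watched on $F\cup(\lambda\cap D)$, written in blocks with $F$ first. Put $Z'=Z_{D\setminus(\lambda\cup F)}$. Taking Schur complements gives $\det L=Z_D/Z'$, $\det L_{11}=Z_{D\setminus\lambda}/Z'$ and $\det L_{22}=Z_{D\setminus F}/Z'$. Also $\sA=-L_{11}^{-1}L_{12}$ and $\sB=-L_{22}^{-1}L_{21}$. Hence $e^{-\Lambda^\omega}=\det(I-\sA\sB)$. The spectral radius of $\sA\sB$ is less than one because the walk leaves $D$, and \eqref{Lambda} follows.
\end{proof}

Since $-\log Z_U$ is the mass of the loops in $U$ under the random walk loop measure, $\Lambda^\omega(\lambda,F)$ is the mass of the loops in $D$ which meet both $\lambda$ and $F$.

\section{Loop-erased random walk and its scaling limit}\label{sec:lerw}

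This section concerns only the uniform tree $T$ and SRW.

\subsection{Hittability and merging of branches}

The next lemma is \cite[Lemma 4.6]{Koz}, as recalled in \cite[Section 3.4]{LS}, combined with the Harnack inequality to move the starting point off the center.

\begin{lem}\label{hit}
For every $M\ge1$ there are $a(M)\in(0,1]$ and $C_M<\infty$ with the following property. Let $v\in D$, $B(v,R)\subset\bD$ and $1/n\le r\le R/4$. With probability at least $1-C_M(r/R)^M$,
\begin{equation}\label{hittable}
\max_{y\in B(v,r)}P^0_y\big(X\text{ leaves $B(v,R)$ before hitting }\gamma_v\big)\le C_M(r/R)^{a(M)}.
\end{equation}
\end{lem}

If \eqref{hittable} holds, we call $\gamma_v$ {\bf $(r,R)$-hittable}. Unless stated otherwise, $M=4$ and $a=a(4)$. It will be important that the set $\cV_z$ below has far fewer than $\rho^{-a}$ points.

\begin{lem}\label{merge}
Let $\rho$ be small enough, $n\ge\rho^{-2}$ and $B(z,3\rho)\subset\bD$. There is a deterministic set of vertices $\cV_z\subset B(z,2\rho)$ with $|\cV_z|\le C\rho^{-a/2}$ such that the event
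\[
\mathcal M_z=\big\{\text{every branch started in $B(z,\rho)$ meets some $\gamma_v$, $v\in\cV_z$, inside }B(z,2\rho)\big\}
\]
has probability at least $1-C\rho^4$.
\end{lem}

\begin{proof}
For $k\ge0$ put $u_k=2^{-k}\rho^{a/6}$, $r_k=\rho u_k$, $R_k=\rho u_k^{1/2}$ and $\ell_k=\rho u_k^{1/4}$. For small $\rho$ we have $\sum_k\ell_k\le\rho/8$. Let $\cV^k$ be a maximal $r_k$-separated set of vertices of $B(z,\rho+\sum_{j\ge k}\ell_j)$, so that $|\cV^k|\le Cu_k^{-3}$. We take $\cV_z=\cV^0$. Let $k_0$ be the first $k$ with $r_k\le1/n$. Then $\cV^{k_0}$ contains every vertex of $B(z,\rho)$. Let $\cA_k$ be the union of the branches from $\cV^0\cup\dots\cup\cV^k$.

Apply Lemma \ref{hit} with $M=6+48/a$. The probability that some $\gamma_v$ with $v\in\cV^k$ and $k<k_0$ is not $(r_k,R_k)$-hittable is at most $C\sum_ku_k^{M/2-3}\le C\rho^4$.

Condition on $\cA_k$, assume that the branches from $\cV^k$ are hittable, and take $y\in\cV^{k+1}$. While SRW stays in $B(y,\ell_k)$, it is within $r_k$ of $\cV^k$. So for small $\rho$ it has probability at least $1/2$ of hitting $\cA_k$ before moving a further distance $3R_k$. By Wilson's algorithm, $\gamma_y$ leaves $B(y,\ell_k)$ before meeting $\cA_k$ with probability at most $C\exp(-cu_k^{-1/4})$. The sum of these bounds over $y$ and $k$ is at most $C\rho^4$.

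Outside the exceptional events, the branch from any point of $\cA_{k+1}$ reaches $\cA_k$ within distance $3\ell_k$. Hence every branch from $B(z,\rho)$ meets $\cA_0$ inside $B(z,2\rho)$.
\end{proof}

\begin{cor}\label{sameexit}
Let $B(z,d)\subset\bD$. For small $\rho$ and $n\ge\rho^{-2}$,
\[
\bP\big(\gamma\cap B(z,d)=\emptyset,\text{ and two branches from $B(z,\rho)$ leave $D\setminus\gamma$ at different points}\big)\le C_d\rho^{a/2}.
\]
\end{cor}

\begin{proof}
Fix $v_0\in\cV_z$. The branch $\gamma_{v_0}$ is $(4\rho,d/2)$-hittable except with probability $C_d\rho^4$. By Wilson's algorithm and a union bound, all $\gamma_v$ with $v\in\cV_z$ then meet $\gamma_{v_0}$ inside $B(z,d)$, except with probability $C_d\rho^{-a/2}\rho^a$. Intersect with $\mathcal M_z$, and note that two branches which meet at a vertex of $D\setminus\gamma$ leave $D\setminus\gamma$ at the same point.
\end{proof}

\subsection{The scaling limit and its characterization}

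For compact sets $K\subset\overline\bD$ and $F\subset\bD$, let $m(K,F)$ be the Brownian loop measure of the loops in $\bD$ which meet both sets. It is finite if $K\cap F=\emptyset$. Put
\[
\Phi_F(K)=\mathbf 1\{K\cap F=\emptyset\}\,e^{-m(K,F)}.
\]
Let $\alpha(F)$ be the probability that Brownian motion from $0$ leaves $\bD$ without hitting $F$. We use the following known results.

\begin{thm}\label{known}
{\rm(a) (\cite{Koz} and \cite[Theorems 1.1 and 1.3]{LS})} The set $\gamma$ converges weakly in the Hausdorff metric to a random compact set $\cK$. The curves $\eta_n$ are tight and converge weakly to a curve $\eta$ which has range $\cK$ and is a measurable function of $\cK$.

{\rm(b) (\cite[Theorem B]{CCLS})} The law of $\cK$ is the unique probability measure on connected compact subsets of $\overline\bD$, containing $0$ and meeting $\partial\bD$ in exactly one point, under which $\Phi_F$ has mean $\alpha(F)$ for every compact $F\subset\bD$.
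\end{thm}

We call $F$ {\bf elementary} if it is a finite union of closed axis-parallel cubes contained in $\bD\setminus\{0\}$. For such $F$, set
\[
\Phi^\omega_F=\mathbf 1\{\gamma\cap F=\emptyset\}\,e^{-\Lambda^\omega(\gamma,F)},
\]
and let $\Phi^0_F$ be the same quantity for SRW.

\begin{lem}\label{Phi0}
Suppose that $\gamma\to\cK$ almost surely along a sequence of values of $n$. Then $\Phi^0_F\to\Phi_F(\cK)$ in $L^1$ for every elementary $F$.
\end{lem}

\begin{proof}
On loops of diameter bounded below in a bounded region, the rescaled random walk loop measure converges weakly to the Brownian one; see \cite[Section 2]{SS}. Suppose that $\cK\cap F=\emptyset$. Apply this convergence to the closed set of loops in $\overline\bD$ which meet $F$ and the closed $\delta$-neighborhood of $\cK$, and then let $\delta\downarrow0$. Almost every Brownian loop contained in $\overline\bD$ is contained in $\bD$, so $\limsup\Lambda^0(\gamma,F)\le m(\cK,F)$.

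Thus $\liminf\Phi_F^0\ge\Phi_F(\cK)$ almost surely. On the other hand, Lemma \ref{avoid} and Theorem \ref{known}(b) give $\bE\Phi^0_F=P^0_0(X\cap F=\emptyset)\to\alpha(F)=\bE\Phi_F(\cK)$. For bounded variables these two facts imply convergence in $L^1$.
\end{proof}

\section{Proof of the key $L^2$-estimate \eqref{KEY}}\label{sec:key}
\subsection{Setup and statement}

Let $\pi$ be a law on probability vectors with mean $\mathbf u$. For $U\subset D$, define a joint law of a forest and an environment by
\begin{equation}\label{joint}
\bP_U(T=a,\ d\omega)=\frac1{Z_U^0}\prod_{x\in U}\omega_x(a_x)\,\pi(d\omega_x),\qquad a\in\cT(U).
\end{equation}
We write $\bP=\bP_D$. The following properties can be read off from \eqref{joint}.
\begin{itemize}
\item[(P1)] $T$ is uniform. Given $T$, the $\omega_x$ are independent, with laws $6p(T_x)\pi(dp)$.
\item[(P2)] $\omega$ has density $Z_U(\omega)/Z^0_U$ with respect to $\pi^{\otimes U}$. Given $\omega$, the forest $T$ is sampled by Wilson's algorithm for the walk in $\omega$.
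\item[(P3)] Given a branch $\gamma_v$, the restriction of $(T,\omega)$ to $U\setminus\gamma_v$ has law $\bP_{U\setminus\gamma_v}$.
\end{itemize}

We use two choices of $\pi$. Each is the law of $(1-s)\delta_e+s\mathbf u$, where $e$ is uniform on $\cE$ and independent of $s$.
\begin{itemize}
\item[(I)] Let $J=\lceil2\log_2n\rceil$. Take $s=0$ with probability $1-\eps$, and $s=2^{-j}$ with probability $\eps/(J+1)$ for each $j=0,\dots,J$. Put $\theta_n=(\log n)/(\eps n)$.
\item[(II)] Take $s=\eps$. Put $\theta_n=1/(\eps n)$.
\end{itemize}

In case (I), let $S$ be the set of vertices at which $\omega_x$ is not a point mass. For fixed $s$, the average of $6p(T_x)$ over $e$ is one. So by (P1), $S$ is a Bernoulli set of density $\eps$ independent of $T$. Outside $S$ we have $\omega_x=\delta_{T_x}$. We may therefore assume that
\begin{equation}\label{inclusion}
\cF_n\subset\sigma(\omega).
\end{equation}
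In case (II), (P1) shows that we may take $\omega_x=(1-\eps)\delta_{\widetilde T_x}+\eps\mathbf u$. Conditioning $T$ on $\omega$ is then the same as conditioning it on $\widetilde T$.

Given a function $\phi$ on the lattice points outside $U$, let $h(z)$ be the $P^\omega_z$-expectation of $\phi$ at the first point of the walk outside $U$. Let $h^0$ be the same function for SRW. We write $\nu_{z,\rho}$ for the uniform law on the lattice points of $B(z,\rho)$. Here is the precise form of \eqref{KEY}.

\begin{prop}\label{key}
There is a universal $C<\infty$ such that in both cases, for all $U\subset D$, all deterministic $\phi$ with values in $[0,1]$, all $z$ and all $\rho\ge2/n$,
\[
\bE_U\Big[\big(\nu_{z,\rho}(h)-\nu_{z,\rho}(h^0)\big)^2\Big]\le C\theta_n/\rho .
\]
\end{prop}

The proof is given at the end of this section, after two lemmas.

\subsection{A covariance identity}

Fix $x\in U$ and an environment on $U\setminus\{x\}$ with $Z_{U\setminus\{x\}}>0$. Let $q(y)$ be the probability that the walk from $y$ leaves $U$ before visiting $x$. Let $b(y)$ be the expectation of $\phi$ at the exit point, restricted to this event. Thus $q(x)=b(x)=0$, and neither function depends on $\omega_x$. Set
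\[
q_e=q(x+e),\qquad b_e=b(x+e),\qquad c_e=b_e-(\bar b/\bar q)\,q_e ,
\]
with $c=0$ if $\bar q=0$. Since $0\le b_e\le q_e$,
\begin{equation}\label{cq}
\bar c=0\qquad\text{and}\qquad|c_e|\le q_e\le1 .
\end{equation}
For a probability vector $p$ with $\langle p,q\rangle>0$, put $t(p)=\langle p,c\rangle/\langle p,q\rangle$. Define
\begin{equation}\label{ThetaGamma}
\Theta_x=\bar q\int\langle p,q\rangle\,t(p)^2\,\pi(dp),\qquad
\Gamma_x=\int\sum_ep_e\big(c_e-t(p)q_e\big)^2\,\pi(dp),
\end{equation}
where both integrals are over $\{\langle p,q\rangle>0\}$. Finally, for $z\in U$, define a measure on environments of $U\setminus\{x\}$ by
\[
d\mu_{z,x}=\frac{Z_{U\setminus\{x\}}}{Z_U^0}\,\big(1-q(z)\big)\,d\pi^{\otimes(U\setminus\{x\})}.
\]
Let $G^\omega$ and $G^0$ denote Green's functions in $U$.

\begin{lem}\label{ward}
We have $\bE_Uh=h^0$. For all $z,z'\in U$,
\begin{align}
\Cov\big(h(z),h(z')\big)&=\sum_{x\in U}G^0(z',x)\int\Theta_x\,d\mu_{z,x},\label{cov}\\
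\sum_{x\in U}\int\Gamma_x\,d\mu_{z,x}&\le\frac14.\label{energy}
\end{align}
The total mass of $\mu_{z,x}$ is $G^0(z,x)$.
\end{lem}

\begin{proof}
Write $p=\omega_x$. The walk from $x$ leaves $U$ without returning to $x$ with probability $\langle p,q\rangle$. By Cramer's rule and the Markov property,
\begin{equation}\label{onesite}
Z_U=Z_{U\setminus\{x\}}\langle p,q\rangle,\qquad\text{and, if $Z_U>0$,}\qquad G^\omega(z,x)=\frac{1-q(z)}{\langle p,q\rangle}.
\end{equation}
If $Z_U>0$, we also have $h(y)=b(y)+(1-q(y))h(x)$ and $h(x)=\langle p,b\rangle/\langle p,q\rangle=\bar b/\bar q+t(p)$. Hence
\begin{equation}\label{gradient}
h(x+e)-h(x)=c_e-t(p)q_e,\qquad \Delta h(x):=\frac16\sum_e\big(h(x+e)-h(x)\big)=-\bar q\,t(p).
\end{equation}

By (P2) and \eqref{onesite}, an expectation under $\bE_U$ is computed by integrating first against $\langle p,q\rangle\pi(dp)$ and then against $(Z_{U\setminus\{x\}}/Z_U^0)\,\pi^{\otimes(U\setminus\{x\})}$. By \eqref{cq}, $\langle p,q\rangle=0$ implies $\langle p,c\rangle=0$. Therefore
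\[
\int\langle p,q\rangle\,t(p)\,\pi(dp)=\int\langle p,c\rangle\,\pi(dp)=\bar c=0 .
\]
It follows that $\bE_U\Delta h(x)=0$ for every $x\in U$, and so $\bE_Uh=h^0$.

Next, $h(z)$ equals $(1-q(z))t(p)$ plus a term which does not depend on $p$. The same computation gives
\[
\bE_U\big[h(z)\Delta h(x)\big]=-\int\Theta_x\,d\mu_{z,x}.
\]
The left side is the Laplacian of $x\mapsto\Cov(h(z),h(x))$, a function which vanishes outside $U$. This proves \eqref{cov}.

The process $h(X_k)$ is a $P^\omega_z$-martingale with values in $[0,1]$. Orthogonality of its increments gives
\[
\sum_{x\in U}G^\omega(z,x)\sum_e\omega_x(e)\big(h(x+e)-h(x)\big)^2\le\frac14 .
\]
Take expectations. The two factors $\langle p,q\rangle$ in \eqref{onesite} cancel, and \eqref{gradient} gives \eqref{energy}.

Finally, $Z_{U\setminus\{x\}}(1-q(z))$ is the total weight of the forests of $U\setminus\{x\}$ in which the branch from $z$ ends at $x$. (For $z=x$ this means all forests.) This weight is affine in each $\omega_y$, so its integral equals its value for SRW. By \eqref{onesite}, that value is $Z_U^0G^0(z,x)$.
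\end{proof}

\subsection{A one-site inequality}

We now compare $\Theta_x$ with $\Gamma_x$. The difficulty comes from directions $e$ for which $q_e$ is much smaller than $\bar q$. The law (I) was chosen so that each relevant ratio $q_e/\bar q$ is matched by a possible value of $s$.

\begin{lem}\label{local}
In case {\rm(I)}, $\Theta_x\le32(J+1)\eps^{-1}\Gamma_x+2^{-J}$. In case {\rm(II)}, $\Theta_x\le6\eps^{-1}\Gamma_x$.
\end{lem}

\begin{proof}
We may assume $\bar q>0$. Let $g(p)$ be the integrand of $\Gamma_x$. If $p=(1-s)\delta_e+s\mathbf u$, then $p\ge s\mathbf u$. Jensen's inequality and $\bar c=0$ give
\begin{equation}\label{jensen}
g(p)\ge s\,\bar q^{\,2}\,t(p)^2 .
\end{equation}
Since $\langle p,q\rangle\le6\bar q$, this proves the claim in case (II).

In case (I), put $r_e=q_e/\bar q$. By the Cauchy--Schwarz inequality, $\langle p,c\rangle^2/\langle p,q\rangle\le\sum_{e:q_e>0}p_ec_e^2/q_e$. Integrating,
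\begin{equation}\label{Thetabound}
\Theta_x\le\frac16\sum_{e:\,q_e>0}\frac{c_e^2}{r_e}.
\end{equation}
If $r_e\le2^{-J}$, then $c_e^2/r_e\le r_e\bar q^{\,2}\le2^{-J}$ by \eqref{cq}. For every other $e$, we claim that some $s\in\{1,2^{-1},\dots,2^{-J}\}$ satisfies
\begin{equation}\label{match}
g\big((1-s)\delta_e+s\mathbf u\big)\ge\frac{c_e^2}{32\,r_e}.
\end{equation}

If $r_e\ge1$, take $s=1$. Then $t=0$ and $g\ge c_e^2/6$. If $2^{-J}<r_e<1$, take the dyadic $s$ with $r_e/2<s\le r_e$, so that $s\le1/2$. Then $|\langle p,c\rangle|=(1-s)|c_e|\ge|c_e|/2$ and $\langle p,q\rangle\le q_e+s\bar q\le2q_e$. Hence $|t(p)|\ge|c_e|/(4q_e)$, and \eqref{match} follows from \eqref{jensen}.

Each pair $(e,s)$ with $s>0$ has probability $\eps/(6(J+1))$. Summing \eqref{match} over $e$ and comparing with \eqref{Thetabound} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We have $\sum_xG^0(y,x)\le(n+1)^2$ and $2^{-J}\le n^{-2}$. Lemmas \ref{ward} and \ref{local} therefore give, in both cases,
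\[
\sum_{x\in U}\int\Theta_x\,d\mu_{y,x}\le Cn\theta_n\qquad\text{for all }y\in U.
\]
Since $G^0(y',x)\le C/(1+n|y'-x|)$, we also have $\sum_{y'}\nu_{z,\rho}(y')G^0(y',x)\le C/(\rho n)$ for every $x$. Averaging \eqref{cov} in both variables gives $\Var(\nu_{z,\rho}(h))\le C\theta_n/\rho$. The mean of $\nu_{z,\rho}(h)$ is $\nu_{z,\rho}(h^0)$.
\end{proof}

\section{Convergence of harmonic functions}\label{sec:harm}

In Sections \ref{sec:harm}--\ref{sec:sens} we work under $\bP$, in either of the two cases, and assume that $\theta_n\to0$.

\subsection{Uniformity in the starting point}

Proposition \ref{key} controls only averages. We now rule out exceptional starting points.

\begin{prop}\label{uniform}
Let $\phi$ be a harmonic polynomial, and let $h_\phi$ be the $\omega$-harmonic function in $D$ with boundary values $\phi$. For every $d>0$,
\[
\max_{x\in B(0,1-d)}|h_\phi(x)-\phi(x)|\to0\qquad\text{in probability.}
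\]
\end{prop}

\begin{proof}
After an affine change, $\phi$ takes values in $[0,1]$ on $2\bD$. Write $h=h_\phi$. Take $\rho$ small compared with $d$, and cover $B(0,1-d)$ by balls $B(z,\rho)$ with centers in a set $\mathcal Z\subset B(0,1-d)$ of size at most $C\rho^{-3}$. Write $\nu_z=\nu_{z,\rho}$. Since $h^0\to\phi$ uniformly, Proposition \ref{key} reduces the claim to
\begin{equation}\label{osc}
\lim_{\rho\to0}\limsup_{n\to\infty}\ \bE\max_{z\in\mathcal Z}\max_{x\in B(z,\rho)}|h(x)-\nu_z(h)|=0 .
\end{equation}

By (P2), $|h(x)-h(y)|\le\bP(\xi_x\ne\xi_y\mid\omega)$. On the event $\mathcal M_z$ of Lemma \ref{merge}, every $x\in B(z,\rho)$ has $\xi_x=\xi_v$ for some $v\in\cV_z$. Let $g_v(y)$ be the $P_y^\omega$-probability that the walk leaves $D$ without hitting $\gamma_v$. By Wilson's algorithm, $\bP(\xi_y\neq\xi_v\mid\omega,\gamma_v)\le g_v(y)$. Hence
\begin{equation}\label{osc2}
\max_{x\in B(z,\rho)}|h(x)-\nu_z(h)|\le\bE\Big[\mathbf 1_{\mathcal M_z^c}+\sum_{v\in\cV_z}\nu_z(g_v)\ \Big|\ \omega\Big].
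\end{equation}

Let $g_v^0$ be the SRW analogue of $g_v$, and put
\[
E_{z,v}=|\nu_z(g_v)-\nu_z(g^0_v)|+\mathbf 1\{\gamma_v\text{ is not $(3\rho,d/2)$-hittable}\}.
\]
Then $\nu_z(g_v)\le C_d\rho^a+E_{z,v}$. By (P3), Proposition \ref{key} applies in $U=D\setminus\gamma_v$. Together with Lemma \ref{hit}, it gives $\bE E_{z,v}\le C(\theta_n/\rho)^{1/2}+C_d\rho^4$.

The deterministic terms $C_d\rho^a$ contribute at most $C_d\rho^{a/2}$ to \eqref{osc2}, for every $z$. For the other terms we bound the maximum over $z$ by the sum. The expectation in \eqref{osc} is thus at most
\[
C_d\rho^{a/2}+C\rho+C_d\,\rho^{-3-a/2}\big((\theta_n/\rho)^{1/2}+\rho^4\big).
\]
Since $a\le1$, this proves \eqref{osc}.
\end{proof}

\subsection{Hitting distributions}

\begin{cor}\label{hitting}
Let $F$ be elementary and let $\psi:F\to[0,1]$ be continuous. Let $u_n(x)$ be the $P^\omega_x$-expectation of $\psi$ at the first visit to $F$, counted as zero if the walk leaves $D$ first. Let $u$ be the same function for Brownian motion. Then $u_n\to u$ in probability, uniformly on compact subsets of $\bD\setminus F$. In particular,
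\begin{equation}\label{alphaconv}
P_0^\omega(X\cap F=\emptyset)\to\alpha(F)\qquad\text{in probability.}
\end{equation}
\end{cor}

\begin{proof}
Passing to a subsequence, we may assume that almost surely $h_\phi\to\phi$ locally uniformly in $\bD$ for all harmonic polynomials $\phi$. The rest of the argument is deterministic and uses half-relaxed limits, as in \cite{BP}. For a uniformly bounded sequence $(f_n)$ of lattice functions, put $f^*(x)=\limsup_{n\to\infty,\,y\to x}f_n(y)$ and $f_*=-(-f)^*$. The function $f^*$ is upper semicontinuous.

Suppose that the $f_n$ are $\omega$-subharmonic in an open set $O\subset\bD$. Let $B$ be a ball with closure in $O$, and let $\phi$ be a harmonic polynomial with $\phi\ge f^*$ on the sphere bounding $B$. The maximum principle for $f_n-h_\phi$ gives $\phi\ge f^*$ in $B$. Hence $f^*$ is subharmonic in $O$. In particular, $u^*$ is subharmonic and $u_*$ is superharmonic in $\bD\setminus F$.

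It remains to check the boundary values. Let $y$ be a boundary point of $F$ and let $\delta>0$. In a small ball around $y$, the function $f_n=(|u_n-\psi(y)|-\delta)^+$ vanishes on $F$ and is $\omega$-subharmonic. So $f^*$ is subharmonic there and vanishes in the interior of $F$, which fills at least $1/8$ of every small ball around $y$. The mean value inequality and upper semicontinuity give $f^*(y)\le\frac78f^*(y)$, that is, $f^*(y)=0$. As $\delta$ is arbitrary, both $u^*$ and $u_*$ tend to $\psi(y)$ at $y$.

Now let $|y|=1$, $\phi(x)=1-x\cdot y$ and $d=\dist(F,\partial\bD)$. The function $h_\phi+1/n$ is non-negative, and it is at least $d/2$ on $F$ for large $n$. Hence $u_n\le(2/d)(h_\phi+1/n)$ and $u^*\le2\phi/d$, which tends to zero at $y$.

The maximum principle now gives $u^*\le u\le u_*$ in $\bD\setminus F$, which is the required convergence.
\end{proof}

\section{Convergence of the loop mass}\label{sec:loop}

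The goal of this section is to remove the environment from $\Phi^\omega_F$.

\begin{prop}\label{loop}
For every elementary $F$, we have $\bE|\Phi^\omega_F-\Phi^0_F|\to0$.
\end{prop}

We begin with a one-sided bound. Fix $d<\dist(F,\partial\bD)$ and let $\mathcal G_d=\{\dist(\gamma,F)\ge d\}$.

\begin{lem}\label{lower}
We have $\mathbf 1_{\mathcal G_d}\big(\Lambda^0(\gamma,F)-\Lambda^\omega(\gamma,F)\big)^+\to0$ in probability.
\end{lem}

\begin{proof}
We work on $\mathcal G_d$ and use the kernels of Lemma \ref{avoid} with $\lambda=\gamma$.

\smallskip\noindent{\it Step 1: reduction to a single trace.} For $y\in F$, let $\kappa(y)$ be the maximum, over $w\in D$ with $\dist(w,F)\ge d$, of the probability that SRW from $w$ on the whole lattice first hits $F$ at $y$. By the Harnack inequality, $\kappa(y)$ is at most a constant times the sum of these probabilities over $C_d$ fixed starting points. Thus
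\[
\sB^0(w,y)\le\kappa(y)\quad\text{for }w\in\gamma\cap D,\qquad\sum_y\kappa(y)\le C_d .
\]
SRW started on $\partial D$ avoids $F$ forever with probability at least $c_d$. By the Harnack inequality along a chain of at most $C_d$ balls following $\gamma$, the same is true from every point of $\gamma$. Hence the rows of $\sA^0\sB^0$ have sums at most $1-c_d$, and $\tr(\sA^0\sB^0)^k\le C_d(1-c_d)^{k-1}$. In view of \eqref{Lambda}, it suffices to prove that for each fixed $k$,
\begin{equation}\label{tracegoal}
\mathbf 1_{\mathcal G_d}\big(\tr(\sA^0\sB^0)^k-\tr(\sA\sB)^k\big)^+\to0\qquad\text{in probability.}
\end{equation}

\smallskip\noindent{\it Step 2: reduction to matrices of fixed size.} Fix a small $\rho$. Let $(\psi_i)$ be a finite continuous partition of unity on $F$, with $\psi_i$ supported in $B(z_i,\rho)$ and $z_i\in F$. Write $\nu_i=\nu_{z_i,\rho}$ and define
\[
\sA_i(w)=\min_{y\in B(z_i,\rho)}\sA(y,w),\qquad Q_{ij}=\sA_i\sB\psi_j,\qquad Q^0_{ij}=\nu_i\sA^0\sB^0\psi_j .
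\]
For $y\in F$ we have $\sA(y,w)\ge\sum_i\psi_i(y)\sA_i(w)$. The difference estimate for non-negative harmonic functions gives $\sA^0(y,w)\le(1+C_d\rho)\sum_i\psi_i(y)\,\nu_i\sA^0(w)$. All entries are non-negative, so cyclicity of the trace gives
\begin{equation}\label{finite}
\tr(\sA\sB)^k\ge\tr Q^k,\qquad\tr(\sA^0\sB^0)^k\le(1+C_d\rho)^k\tr(Q^0)^k .
\end{equation}

\smallskip\noindent{\it Step 3: comparison of $Q$ and $Q^0$.} Let $\delta_i$ be the conditional probability, given $\omega$ and $\gamma$, that two branches from $B(z_i,\rho)$ leave $D\setminus\gamma$ at different points. By Wilson's algorithm, $\sA(y,w)$ is the conditional probability that $\gamma_y$ leaves $D\setminus\gamma$ at $w$. So $\sA_i(w)$ is at least the conditional probability that all branches from $B(z_i,\rho)$ leave at $w$. It follows that $\nu_i\sA-\sA_i$ is a non-negative measure of mass at most $\delta_i$. By Corollary \ref{sameexit},
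\begin{equation}\label{deltai}
\bE[\delta_i\mathbf 1_{\mathcal G_d}]\le C_d\rho^{a/2}.
\end{equation}

Below, $o(1)$ denotes quantities which tend to zero in probability as $n\to\infty$ with $\rho$ fixed. We have $\sB\psi_j\ge\sB^0\psi_j-o(1)$ uniformly on $\gamma\cap D$. Indeed, Corollary \ref{hitting} applies away from $\partial\bD$, while $\sB^0\psi_j$ is uniformly small near $\partial\bD$. Put $\kappa_j=\sum_y\kappa(y)\psi_j(y)$. Then
\[
Q_{ij}\ \ge\ \sA_i\sB^0\psi_j-o(1)\ \ge\ \nu_i\sA\sB^0\psi_j-\delta_i\kappa_j-o(1)\ \ge\ Q^0_{ij}-\delta_i\kappa_j-o(1).
\]
The last step uses (P3) and Proposition \ref{key} in $U=D\setminus\gamma$, with boundary values $\sB^0\psi_j$ on $\gamma\cap D$ and zero on $\partial D$.

We have $Q_{ij}\ge0$, $0\le Q^0_{ij}\le\kappa_j$ and $\sum_j\kappa_j\le C_d$. Replacing the $k$ factors one at a time gives
\[
\tr Q^k\ge\tr(Q^0)^k-kC_d^{k-1}\sum_i\delta_i\kappa_i-o(1).
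\]
The $\kappa_i$ are deterministic, so by \eqref{deltai} the sum has expectation at most $C_d\rho^{a/2}$ on $\mathcal G_d$. Combine this with \eqref{finite}, and let $n\to\infty$ and then $\rho\to0$. This proves \eqref{tracegoal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loop}]
Let $F_d$ be an elementary set containing the $d$-neighborhood of $F$, chosen so that $F_d\downarrow F$ as $d\downarrow0$. By (P2), Lemma \ref{avoid} and \eqref{alphaconv},
\[
\bE[\Phi^\omega_F\mathbf 1_{\mathcal G_d^c}]\le\bE P_0^\omega(X\cap F=\emptyset,\ X\cap F_d\ne\emptyset)\to\alpha(F)-\alpha(F_d),
\]
and the right side vanishes as $d\downarrow0$. Together with Lemma \ref{lower}, this gives $\bE(\Phi^\omega_F-\Phi^0_F)^+\to0$. Both $\bE\Phi^\omega_F$ and $\bE\Phi^0_F$ converge to $\alpha(F)$, so the negative part tends to zero as well.
\end{proof}

\section{Independence in the natural parametrization}\label{sec:sens}

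We first treat $\gamma$ as a compact set.

\begin{prop}\label{sets}
Let $f$ be a $[0,1]$-valued function on compact sets which is continuous in the Hausdorff metric. Then $\bE[f(\gamma)\mid\omega]\to\bE f(\cK)$ in $L^2$.
\end{prop}

\begin{proof}
Put $Y_n=\bE[f(\gamma)\mid\omega]$. Along a subsequence of any given sequence, $(\gamma,Y_n)$ converges in law to some $(\cK,Y)$. Let $F$ be elementary. By Proposition \ref{loop}, Lemma \ref{avoid} and \eqref{alphaconv},
\[
\bE[Y_n\Phi^0_F]=\bE[Y_n\Phi^\omega_F]+o(1)=\bE\big[Y_nP^\omega_0(X\cap F=\emptyset)\big]+o(1)=\alpha(F)\,\bE Y_n+o(1).
\]
Skorokhod's representation and Lemma \ref{Phi0} give
\begin{equation}\label{tilted}
\bE[Y\Phi_F(\cK)]=\alpha(F)\,\bE Y .
\end{equation}
A compact set $F\subset\bD\setminus\{0\}$ is a decreasing intersection of elementary sets $F_j$. We then have $\Phi_{F_j}\uparrow\Phi_F$ and $\alpha(F_j)\uparrow\alpha(F)$. If $0\in F$, both sides of \eqref{tilted} vanish. So \eqref{tilted} holds for all compact $F\subset\bD$.

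The law of $\cK$ weighted by $(1+Y)/(1+\bE Y)$ therefore satisfies the conditions of Theorem \ref{known}(b), and it must equal the law of $\cK$. Hence $\Cov(Y,f(\cK))=0$. Since $\Var Y_n=\Cov(Y_n,f(\gamma))$, the variance of $Y_n$ tends to zero along the subsequence. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(i)}]
Use case (I). By \eqref{inclusion}, Proposition \ref{sets} remains true with $\cF_n$ in place of $\omega$. For $f$ and $g$ as in that proposition,
\[
\bE[f(\gamma)g(\gamma')]=\bE\Big[\bE[f(\gamma)\mid\cF_n]\ \bE[g(\gamma)\mid\cF_n]\Big]\to\bE f(\cK)\,\bE g(\cK).
\]
By Theorem \ref{known}(a), the pairs $(\eta_n,\eta_n')$ are tight. In any subsequential limit, both curves have the law of $\eta$, and we have just shown that their ranges are independent. Each curve is a measurable function of its range, so the curves are independent.
\end{proof}

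\begin{proof}[Proof of Theorems \ref{quenched} and \ref{hidden}]
The variance of $\bE[f(\eta_n)\mid\cF_n]$ equals $\Cov(f(\eta_n),f(\eta_n'))$, which tends to zero by Theorem \ref{main}(i). This proves Theorem \ref{quenched}. For Theorem \ref{hidden}, use case (II) and apply the same two arguments to a pair of trees which are conditionally independent given $\omega$.
\end{proof}

\section{Stability below the threshold}\label{sec:stab}

Theorem \ref{main}(ii) follows from a quantitative bound.

\begin{prop}\label{stable}
For all $n\ge2$ and $\eps\in(0,1]$, we have $\bE\,d_{\rm Haus}(\gamma,\gamma')\le C(\eps n\log n+n^{-1})$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}{\rm(ii)}]
By Proposition \ref{stable}, the two curves in any subsequential limit of $(\eta_n,\eta_n')$ have the same range. By Theorem \ref{known}(a), they are given by the same measurable function of this range.
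\end{proof}

In the rest of this section we rescale the lattice to have mesh one, so that $D$ has radius $n$. All walks are SRW. Let $H_A$ be the first time $k\ge0$ at which the walk is in $A\cup\partial D$, and define
\[
\cW(A)=\sum_{x\in A\cap D}\ \sum_{y\sim x}E^0_y\big[\diam X[0,H_A]\big].
\]
Enlarging $A$ stops the walks earlier, so $\cW(A\cup A')\le\cW(A)+\cW(A')$.

\begin{lem}\label{offspring}
Let $X$ start at $y\in D$, and let $\tau\ge1$ be a stopping time not exceeding the exit time from $D$. Put $L=\diam X[0,\tau]$. Then
\[
E^0_y\,\cW\big(\LE(X[0,\tau])\big)\le Cn\log n\cdot E^0_yL .
\]
\end{lem}

\begin{proof}
Write $A=\LE(X[0,\tau])$. For $r=1,2,4,\dots$, let
\[
e_r=\sum_{x\in A\cap D}\sum_{y'\sim x}P^0_{y'}\big(\diam X'[0,H_A]\ge r\big),
\]
where $X'$ is an independent walk. Then $\cW(A)\le2\sum_{r\le2n+2}re_r$. For $r<16$ we use $e_r\le6|A|\le12\tau$.

Let $r\ge16$. Cut $X[0,\tau]$ into pieces, ending a piece when the walk is at distance at least $r/16$ from the start of that piece. Let $N_r$ be the number of completed pieces. There is at most one further piece. By orthogonality of martingale increments, $(r/16)^2E_y^0N_r\le E_y^0\tau$.

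Let $A'$ be the intersection of $A$ with one piece. It lies in a closed ball of radius $r/8$. A walk of diameter at least $r$ reaches distance $r/2$ from the center of this ball, and from there it avoids $A'$ forever with probability at least $c$. So the vertices of $A'$ contribute to $e_r$ at most
\[
C\sum_{x\in A'}\sum_{y'\sim x}P^0_{y'}(X'\text{ never hits }A')\le C\,{\rm cap}(A')\le C\min(r,L).
\]
Thus $e_r\le C(rN_r+L)$. Summing over $r$ gives $E_y^0\cW(A)\le C(\log n)E^0_y\tau+CnE^0_yL$. Finally, $E_y^0\tau=E_y^0|X_\tau-y|^2\le(2n+2)E_y^0L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
We explore $T$ in generations. Put $\cA_{-1}=\emptyset$ and $\cA_0=\Sigma_0=\gamma$. Given $\cA_k$, let
\[
I_k=\big\{(x,y):\ x\in S\cap(\cA_k\setminus\cA_{k-1}),\ y\sim x,\ y\in D\setminus\cA_k\big\}.
\]
For $(x,y)\in I_k$, let $\lambda_y$ be the branch $\gamma_y$ stopped on reaching $\cA_k\cup\partial D$. Let $\Sigma_{k+1}$ be the union of these paths, and let $\cA_{k+1}=\cA_k\cup\Sigma_{k+1}$.

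The set $\bigcup_k\cA_k$ is closed under following the arrows of $T$, and it contains every neighbor in $D$ of each of its vertices in $S$. It therefore contains $\gamma'\cap D$.

Define
\[
W_k=\sum_{(x,y)\in I_k}E^0_y\big[\diam X[0,H_{\cA_k}]\big].
\]
When $\cA_k$ is revealed, the set $S$ has been examined only on $\cA_{k-1}$. Since $\cA_k\setminus\cA_{k-1}\subset\Sigma_k\subset\cA_k$, we get $\bE W_k\le\eps\,\bE\cW(\Sigma_k)$.

Given the exploration up to and including $I_k$, the rest of $T$ is a uniform forest of $D\setminus\cA_k$. So each $\lambda_y$ has the law of the loop-erasure of SRW from $y$ stopped at time $H_{\cA_k}$. By subadditivity and Lemma \ref{offspring},
\[
\bE\cW(\Sigma_{k+1})\le Cn\log n\cdot\bE W_k,\qquad\bE\cW(\Sigma_0)\le Cn\log n\cdot(2n+2).
\]
Hence $\bE W_k\le(2n+2)(C\eps n\log n)^{k+1}$.

Every point of $\lambda_y$ is within distance $1+\diam\lambda_y\le2\diam\lambda_y$ of $\cA_k$, and $\bE\sum_{I_k}\diam\lambda_y\le\bE W_k$. If $C\eps n\log n\le1/2$, it follows that
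\[
\bE\max_{x\in\gamma'}\dist(x,\gamma)\le1+2\sum_{k\ge0}\bE W_k\le1+C'\eps n^2\log n .
\]
The pair $(T,T')$ is exchangeable, so the same bound holds with $\gamma$ and $\gamma'$ interchanged. Dividing by $n$ proves the proposition in this case. In the remaining case it is trivial, because the Hausdorff distance is bounded.
\end{proof}

\end{document}
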